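\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage[a4paper,margin=1.2in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\renewcommand{\AA}{\mathbb A}
\newcommand{\GG}{\mathbb G}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\sD}{\mathscr D}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Sl}{Sl}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\dlog}{dlog}
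\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\length}{length}

\title[An index formula on rigid analytic domains]{An index formula for holonomic $\mathscr D$-modules on rigid analytic domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a holonomic $\mathscr D$-module on a smooth algebraic variety over $\mathbb C(\!(t)\!)$. We compute the Euler characteristic of its de Rham cohomology on every quasi-compact rigid analytic domain, in any dimension. It is a local intersection number, in which the $p$-cycle of $M$ takes the place of the characteristic cycle.
\end{abstract}

\maketitle

\section{Introduction}

An index formula expresses the Euler characteristic of the de Rham cohomology of a system of differential equations in geometric terms. For a connection on a complex algebraic curve, Deligne's formula does this through the rank and the irregularities at infinity. For a holonomic $\sD$-module on a smooth complex projective variety, the Dubson--Kashiwara formula gives the index as the intersection number of the characteristic cycle with the zero section. Explicit versions for irregular connections can be found in \cite{KT}.

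Over a nonarchimedean field one asks for the index on an analytic domain, such as an affinoid. In dimension one this problem goes back to P.~Robba \cite{Rob}. The index theorems of G.~Christol and Z.~Mebkhout \cite{CM} and of J.~Poineau and A.~Pulita \cite{PP} solve it in terms of the radii of convergence of solutions at the boundary. They require a non-Liouville condition, which is empty in residue characteristic zero. K.~Kedlaya's survey \cite[\S7]{Ked2} explains how these local formulas refine the formula of Deligne.

Much less is known in higher dimension when there is no Frobenius structure. Radii of convergence on polyannuli were studied by Kedlaya and L.~Xiao \cite{KX}. Over $K=k(\!(t)\!)$, with $k$ of characteristic zero, F.~R\k{a}czka \cite{Ra2} proved that a holonomic module $M$ on a smooth quasi-compact and quasi-separated rigid space $U$ has finite dimensional de Rham cohomology. Hence the index
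\[
\chi(U,M)=\sum_i(-1)^i\dim_K H^i_{\dR}(U,M)
\]
is defined. To our knowledge, no geometric formula for it has been available on domains with boundary of dimension greater than one. We give such a formula for all holonomic modules of algebraic origin and all quasi-compact domains. No assumption is made on the singularities of the module or on the reduction of the domain.

The characteristic cycle cannot serve this purpose. Let $v$ be the valuation of $K$, with $v(t)=1$, and consider the connection $d+dg$ on $\GG_m$, where $g=c(x+x^{-1})$ and $c\in K^\times$. Its characteristic cycle does not depend on $c$, even after extension to the projective line. Yet its index on the circle $|x|=1$ is $-2$ if $v(c)\le0$ and $0$ if $v(c)>0$. We need a cycle that is not conical and that retains the sizes of the coefficients. We find it in positive characteristic.

A \emph{reduction} of $K$ is a ring homomorphism $\varphi\colon R\to L$, where $R\subset K$ is a finitely generated ring and $L$ is an algebraically closed field of characteristic $p>0$ with a real valuation, also denoted by $v$. It \emph{respects} a finite set $S\subset K^\times$ if $S\subset R$ and $v(\varphi(a))=v(a)$ for all $a\in S$. A statement holds for \emph{almost all} reductions if it holds for all reductions respecting some fixed $S$. Such reductions exist for every large $p$ (Lemma~\ref{existence}).

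Let $V$ be a smooth $K$-variety of pure dimension $n$ and let $M$ be a holonomic $\sD_V$-module. For almost all $\varphi$ we obtain a module $M_\varphi$ on an $L$-variety $V_\varphi$. Its $p$-curvature defines an effective $n$-dimensional cycle $\Lambda(M_\varphi)$ on $T^*V_\varphi$. This is the \emph{$p$-cycle} introduced by M.~Kontsevich \cite{Kon}; see Subsection~\ref{pcycles}.

Let $f=(f_1,\dots,f_N)$ be a closed embedding of an open subvariety $V'\subset V$ into $\GG_m^N$. We call the affinoid
\[
U_f=\{|f_1|=\dots=|f_N|=1\}\subset V'^{\,\an}
\]
a \emph{unit domain}. Every quasi-compact open subset of $V^\an$ is a finite union of unit domains, and intersections of unit domains are unit domains (Lemma~\ref{cover}). For an $n$-dimensional cycle $\Lambda$ on the cotangent bundle, let $\nu(\Lambda,f)$ be the number of points at which $\Lambda$ meets the graph of
\[
s_1\dlog f_1+\dots+s_N\dlog f_N
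\]
and at which $|f_1|=\dots=|f_N|=1$. Here the $s_i$ are indeterminates with the Gauss valuation, and points are counted with multiplicity (Subsection~\ref{numbers}).

\begin{thm}\label{Main}
Let $M$ be a holonomic $\sD$-module on a smooth $K$-variety $V$ of pure dimension $n$.
\begin{enumerate}
\item If $U_f\subset V^\an$ is a unit domain, then for almost all reductions $\varphi$
\[
\chi(U_f,M)=(-1)^n\,\nu\bigl(\Lambda(M_\varphi),f_\varphi\bigr).
\]
\item Let $U\subset V^\an$ be any quasi-compact open subset. Write it as a union of unit domains $U_1,\dots,U_r$, and write $\bigcap_{i\in I}U_i=U_{f_I}$. Then for almost all reductions $\varphi$
\[
\chi(U,M)=(-1)^n\sum_{\emptyset\ne I\subset\{1,\dots,r\}}(-1)^{|I|-1}\,\nu\bigl(\Lambda(M_\varphi),f_{I,\varphi}\bigr).
\]
\end{enumerate}
\end{thm}

The set of admissible reductions depends on the domain. This dependence disappears in the limit $p\to\infty$, so that a single algebraic cycle in characteristic zero accounts for all the indices of $M$.

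\begin{thm}\label{OneCycle}
For $V$ and $M$ as above, there are an algebraically closed valued field extension $\mathbf L$ of $K$, possibly of higher rank, and an effective $n$-dimensional cycle $\Lambda$ on $T^*V_{\mathbf L}$ such that
\[
\chi(U_f,M)=(-1)^n\,\nu(\Lambda,f)
\]
for every unit domain $U_f\subset V^\an$.
\end{thm}

Properties of the $p$-curvature now become properties of the index.

\begin{cor}\label{Consequences}
Let $V$ and $M$ be as above, let $U\subset V^\an$ be a quasi-compact open subset, and let $E$ be a vector bundle of rank $\rho$ with an integrable connection on $V$.
\begin{enumerate}
\item We have $\chi(U,E^\vee)=\chi(U,E)$.
\item If almost all reductions of $E$ have nilpotent $p$-curvature, then $\chi(U,M\otimes E)=\rho\,\chi(U,M)$.
\item Suppose that $V=\AA^n$ and that $M$ has Bernstein multiplicity $e$. Let $g_1,\dots,g_r$ be nonconstant polynomials that generate $\cO(V)$, and let $d$ be the sum of their degrees. If $U=\{|g_1|\le1,\dots,|g_r|\le1\}$, then $|\chi(U,M)|\le 3^r e\,(2d+1)^n$.
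\end{enumerate}
\end{cor}

By a theorem of N.~Katz \cite{Katz}, part (2) applies to the Gauss--Manin connections of smooth projective families.

The proof of Theorem~\ref{Main} compares both sides with a third quantity. Direct image reduces the problem to $V=\GG_m^N$. The Mellin transform of $M$ is then a finite dimensional vector space on which the coordinates act as commuting difference operators. These operators have a joint slope decomposition, which gives a finite multiset $\Sl(M)\subset\QQ^N$. In Section~\ref{Torus} we complete the ring of differential operators and reduce modulo $t$. This removes all the nonzero slopes and does not change the index, so the index is, up to sign, the multiplicity of $0$ in $\Sl(M)$. In Section~\ref{Curvature} we show that $\Sl(M)$ is determined by the valuations of finitely many minors. These valuations survive reduction to characteristic $p$, where they control the eigenvalues of the $p$-th powers of the difference operators. Those eigenvalues describe the intersection points of the theorem.

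Several ingredients come from earlier work. The invariance of de Rham cohomology under completion, and the passage to the reduction of a lattice, are due to R\k{a}czka \cite{Ra1,Ra2}. The algebraic index on a torus was computed by F.~Loeser and C.~Sabbah \cite{LS}. Graphs of generic logarithmic forms were used to compute topological Euler characteristics by J.~Franecki and M.~Kapranov \cite{FK} and by J.~Huh \cite{Huh}. Katz \cite{Katz} and T.~Mochizuki \cite{Moc} used the $p$-curvature to detect irregular singularities, and in one variable its description through the Euler operator appears in \cite{BCS}.

\begin{ex}
Let $M$ be the connection $d+dg$ on $\GG_m^2$, where
\[
g=c_1x+c_2y+\frac{c_3}{xy},\qquad c_i\in K^\times .
\]
Its $p$-cycle is the graph of $dg$ (Example~\ref{exponential}). Put $z=c_3/xy$ and $c=c_1c_2c_3$. The intersection points are given by
\[
c_1x=z+s_1,\qquad c_2y=z+s_2,\qquad z(z+s_1)(z+s_2)=c .
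\]
If $v(c)\le0$, then at each of the three solutions all three factors of the last product have valuation $v(c)/3$. If $v(c)>0$, then at each solution one factor has valuation $v(c)$ and the other two are units, and each factor is the small one exactly once. So the index on $\{|x|=|y|=1\}$ equals $3$ if $v(c_1)=v(c_2)=v(c_3)\le0$. It equals $1$ if two of the $v(c_i)$ vanish and the third is positive, and it equals $0$ in all other cases.
\end{ex}

Two limitations should be stated. The domain in Theorem~\ref{Main} is arbitrary, but the module must be algebraic, since we do not know how to attach a $p$-cycle to a module that is only defined analytically. Also, the formula is not expressed through radii of convergence, as the formulas for curves are. It would be interesting to derive a formula of that shape from Theorem~\ref{OneCycle}.

\section{Preliminary results on domains, reductions and $p$-cycles}\label{Preliminaries}

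Throughout, $K=k(\!(t)\!)$ with $k$ a field of characteristic zero. Varieties are separated, and $\sD$-modules are left modules. We refer to \cite{HTT} for algebraic $\sD$-modules.

\subsection{De Rham cohomology on analytic domains}
Let $M$ be a coherent $\sD_V$-module and let $U\subset V^\an$ be open. We write $H^i_{\dR}(U,M)$ for the hypercohomology on $U$ of the de Rham complex of $M^\an$, placed in degrees $0,\dots,n$. As an $\cO_V$-module, $M$ is a filtered colimit of coherent modules. So if $V$ is affine and $U$ is affinoid, Tate's acyclicity theorem shows that $H^i_{\dR}(U,M)$ is computed by the de Rham complex of $\cO(U)\otimes_{\cO(V)}M(V)$.

\begin{lem}[{\cite[Lemma 4.2]{Ra2}}]\label{embedding}
Let $i\colon X\to Y$ be a closed embedding of smooth rigid varieties, of codimension $c$, and let $\mathscr M$ be a coherent $\sD_X$-module. Then $H^j_{\dR}(X,\mathscr M)\simeq H^{j+c}_{\dR}(Y,i_+\mathscr M)$ for all $j$.
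\end{lem}

In adapted local coordinates $i_+\mathscr M=\bigoplus_\alpha\partial^\alpha\mathscr M$, where $\partial^\alpha$ runs over the monomials in the normal derivatives. The same description holds for smooth schemes over any ring. In particular, direct image along a closed embedding commutes with analytification and with change of the base ring.

\begin{lem}\label{cover}
The intersection of two unit domains is a unit domain. Every quasi-compact open subset of $V^\an$ is a finite union of unit domains.
\end{lem}

\begin{proof}
Let $f$ and $g$ be closed embeddings of $V'$ and $V''$ into tori. Since $V$ is separated, $(f,g)$ is a closed embedding of $V'\cap V''$, and $U_f\cap U_g=U_{(f,g)}$.

For a closed embedding $g$ of an open subvariety $V'\subset V$ into $\AA^r$, put $B_g=\{|g_1|\le1,\dots,|g_r|\le1\}$. These affinoids cover $V^\an$. Hence a quasi-compact open subset is a finite union of rational subdomains $\{|h_j|\le|h_0|\text{ for all }j\}$ of sets $B_g$. As $\cO(V')$ has dense image in $\cO(B_g)$, we may take $h_j\in\cO(V')$. The function $h_0$ is invertible on the subdomain, so $|t^c/h_0|\le1$ there for some $c$. The subdomain therefore equals $B_{g'}$, where $g'=(g,\,h_j/h_0,\,t^c/h_0)$ is a closed embedding of $V'\cap\{h_0\neq0\}$.

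Finally, the closed unit disc is the union of $\{|y|=1\}$ and $\{|y-1|=1\}$. So $B_g$ is the union of the unit domains $U_{g-\epsilon}$ with $\epsilon\in\{0,1\}^r$.
\end{proof}

\subsection{Reductions}

\begin{lem}\label{existence}
Let $S\subset K^\times$ be finite. For every sufficiently large prime $p$ there is a reduction of characteristic $p$ that respects $S$.
\end{lem}

\begin{proof}
Write $a=t^{v(a)}u_a$ for $a\in S$, and let $B\subset k[\![t]\!]$ be the ring generated by $t$ and the $u_a^{\pm1}$. The ring $B/tB$ maps to $k$. By generic freeness it becomes a nonzero free $\ZZ[1/b]$-module after inverting some integer $b$. Hence for $p\nmid b$ the element $t$ is neither a zero divisor nor a unit in $B/pB$.

Choose a maximal ideal $\mathfrak m$ of $B/pB$ containing $t$, and a minimal prime $\mathfrak p\subset\mathfrak m$. Then $t\notin\mathfrak p$. The noetherian local domain $((B/pB)/\mathfrak p)_{\mathfrak m}$ is dominated by a discrete valuation ring. Normalize its valuation by $v(t)=1$ and extend it to an algebraic closure $L$ of the fraction field. The $u_a$ map to units, so $B[1/t]\to L$ respects $S$.
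\end{proof}

A smooth variety $V$, a coherent $\sD_V$-module $M$ and an embedding $f$ have models over a finitely generated subring of $K$. Over such rings, and in characteristic $p$, we use crystalline differential operators, that is, operators without divided powers. For almost all $\varphi$, base change of the models gives $V_\varphi$, $M_\varphi$ and $f_\varphi$. Two models become isomorphic over a larger finitely generated ring, so statements about almost all reductions do not depend on the choice of a model. By including $b!$ in $S$ we can always assume that $p>b$.

\subsection{The $p$-cycle}\label{pcycles}
Let $X$ be a smooth variety of pure dimension $n$ over an algebraically closed field $L$ of characteristic $p$. For a function $h$ and a vector field $\xi$, put
\[
\psi(h)=h^p,\qquad \psi(\xi)=\xi^p-\xi^{[p]},
\]
where $\xi^{[p]}$ is the $p$-th iterate of $\xi$ as a derivation. By \cite[\S\S1--2]{BMR}, these formulas define a ring isomorphism $\psi$ from $\cO_{T^*X}$ onto the centre of $\sD_X$, and $\sD_X$ is an Azumaya algebra of degree $p^n$ over its centre. Note that $\psi$ raises constants to the $p$-th power. With this convention no Frobenius twist of $X$ appears.

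Through $\psi$, a coherent $\sD_X$-module $P$ becomes a coherent sheaf on $T^*X$. Suppose that its support has dimension at most $n$. We set
\[
\Lambda(P)=p^{-n}\sum_Y\length_Y(P)\,[Y],
\]
where $Y$ runs over the $n$-dimensional components of the support and the length is taken at the generic point. The coefficients are integers, because the dimension of a module over a central simple algebra of degree $p^n$ is divisible by $p^n$.

\begin{ex}\label{exponential}
Let $P$ be the connection $d+dg$. In \'etale coordinates, $\partial_i^p$ acts on $P$ as multiplication by $(\partial_ig)^p+\partial_i^p(g)=(\partial_ig)^p$. Since $P$ has rank $p^n$ over the ring of $p$-th powers, $\Lambda(P)$ is the graph of $dg$ with multiplicity one.
\end{ex}

The next two lemmas are known; see T.~Bitoun \cite{Bit}. We include the short proofs. Bitoun also proves that the $p$-supports of a holonomic module are Lagrangian, which we will not need.

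\begin{lem}\label{push}
Let $g\colon X\to Y$ be a closed embedding of smooth $L$-varieties, and let $q\colon T^*Y|_X\to T^*X$ be the natural surjection. The support of $g_+P$ is the preimage under $q$ of the support of $P$. If the latter has dimension at most $\dim X$, then $\Lambda(g_+P)=q^*\Lambda(P)$.
\end{lem}

\begin{proof}
Choose \'etale coordinates $y_1,\dots,y_N$ on $Y$ such that $X=\{y_{n+1}=\dots=y_N=0\}$. Then $g_+P=\bigoplus_\alpha\partial^\alpha P$, where $\partial^\alpha$ runs over the monomials in $\partial_{n+1},\dots,\partial_N$. The central elements $h^p$ and $\partial_1^p,\dots,\partial_n^p$ act through their action on $P$. The elements $\partial_{n+1}^p,\dots,\partial_N^p$ act freely on the monomials, with a basis given by those whose exponents are all less than $p$. So $g_+P$ is locally a direct sum of $p^{N-n}$ copies of $q^*P$.
\end{proof}

\begin{lem}\label{degree}
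Let $M$ be a holonomic $\sD$-module on $\AA^r_K$ with Bernstein multiplicity $e$. For almost all $\varphi$, the support of $M_\varphi$ in $\AA^{2r}_L$ has dimension at most $r$, and $\deg\Lambda(M_\varphi)\le e$.
\end{lem}

\begin{proof}
Choose a good Bernstein filtration $F$ on a model of $M$. By generic freeness we may assume that its graded pieces are projective over the base ring. Then
\[
\dim_L F_jM_\varphi=e\,j^r/r!+O(j^{r-1}).
\]
For some $c$, the space $F_cM_\varphi$ generates $M_\varphi$ over the centre. If $h$ is a polynomial of degree at most $j$ on $\AA^{2r}_L$, then $\psi(h)$ maps $F_cM_\varphi$ into $F_{c+pj}M_\varphi$. So the Hilbert function of $M_\varphi$ as a sheaf on $\AA^{2r}_L$ is at most $e\,p^rj^r/r!+O(j^{r-1})$. Both assertions follow.
\end{proof}

Applying these lemmas to a finite affine cover, we see that $\Lambda(M_\varphi)$ is defined for every holonomic $M$ and almost all $\varphi$.

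\subsection{Local intersection numbers}\label{numbers}
Let $L$ be an algebraically closed valued field, of any characteristic and any rank. Give $L(s)=L(s_1,\dots,s_N)$ the Gauss valuation, for which the valuation of a polynomial is the least valuation of a coefficient. Let $X$ be a smooth $L$-variety of pure dimension $n$, let $\Lambda$ be an effective $n$-dimensional cycle on $T^*X$, and let $f$ be a closed embedding of an open subvariety $X'\subset X$ into $\GG_m^N$. The map
\[
q\colon X'\times\AA^N=T^*\GG_m^N|_{X'}\longrightarrow T^*X',\qquad (x,s)\longmapsto\Bigl(x,\sum_i s_i\dlog f_i\Bigr),
\]
is a surjection of vector bundles, so $q^*\Lambda$ has dimension $N$. Its generic fibre over $\AA^N$ is a zero-cycle $Z$ on $X'_{L(s)}$. This is the intersection of $\Lambda$ with the graph of $\sum s_i\dlog f_i$.

Extend the valuation to an algebraic closure of $L(s)$. Let $\Val(\Lambda,f)$ be the multiset of the vectors
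\[
\bigl(v(f_1(z)),\dots,v(f_N(z))\bigr),
\]
where $z$ runs over the geometric points of $Z$ with their multiplicities. Any two extensions of the valuation are conjugate, so this multiset does not depend on the extension. We define $\nu(\Lambda,f)$ to be the multiplicity of $0$ in $\Val(\Lambda,f)$.

\section{$\sD$-modules on the unit torus}\label{Torus}

In this section and the next, $M$ is a holonomic module over
\[
D=K[x_1^{\pm1},\dots,x_N^{\pm1}][\theta_1,\dots,\theta_N],\qquad\theta_i=x_i\partial_i,
\]
the ring of differential operators on $\GG_m^N$. We write $\TT=\{|x_1|=\dots=|x_N|=1\}$. We will attach to $M$ a finite multiset $\Sl(M)\subset\QQ^N$ of \emph{slopes} and prove the following.

\begin{prop}\label{IndexSlopes}
The spaces $H^i_{\dR}(\TT,M)$ are finite dimensional, and $(-1)^N\chi(\TT,M)$ is the multiplicity of $0$ in $\Sl(M)$.
\end{prop}

\subsection{Slopes of the Mellin transform}
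In the basis $\dlog x_i$, the de Rham complex of a $D$-module $P$ is the Koszul complex $\Kos(P)$ of the operators $\theta_1,\dots,\theta_N$, placed in degrees $0,\dots,N$.

\begin{thm}[Loeser--Sabbah \cite{LS}; see also {\cite[\S3]{BBKP}}]\label{LoeserSabbah}
Let $P$ be a holonomic $\sD$-module on $\GG_m^N$ over a field $\kappa$ of characteristic zero. Then $\kappa(\theta)\otimes_{\kappa[\theta]}P$ is finite dimensional over $\kappa(\theta)$, and its dimension is $(-1)^N$ times the Euler characteristic of $\Kos(P)$.
\end{thm}

Give $F=K(\theta)$ the Gauss valuation. Its valuation ring $\cO_F$ is the localization of $k[\![t]\!][\theta]$ at the prime ideal $(t)$, and its residue field is $k(\theta)$. Let $\widehat F$ be the completion, and put
\[
W=F\otimes_{K[\theta]}M,\qquad \widehat W=\widehat F\otimes_FW,\qquad m=\dim_FW .
\]
For $a\in\ZZ^N$, the substitution $\tau_a\colon\theta\mapsto\theta-a$ is an isometric automorphism of $F$ and of $\widehat F$. The monomial $x^a$ acts on $W$ and on $\widehat W$ as a $\tau_a$-semilinear bijection. We use the classical slope decomposition in the following form.

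\begin{thm}[{see \cite[\S14.4]{Ked1}}]\label{Dieudonne}
Let $\tau$ be an isometric automorphism of a complete discretely valued field, fixing a uniformizer $t$. Let $\Phi$ be a $\tau$-semilinear bijection of a finite dimensional vector space $H$. Then $H$ is a direct sum of $\Phi$-stable subspaces $H_c$, $c\in\QQ$, such that for $c=a/b$ with $b>0$ the operator $t^{-a}\Phi^b$ maps some lattice of $H_c$ onto itself.
\end{thm}

Fix a basis of $\widehat W$. For $u\in\widehat W$, let $v(u)$ be the least valuation of a coordinate of $u$.

\begin{lem}\label{joint}
There are a decomposition $\widehat W=\bigoplus_{w\in\QQ^N}W_w$, stable under all $x^a$, and a constant $C$ such that
\begin{equation}\label{growth}
\bigl|v(x^au)-v(u)-\langle a,w\rangle\bigr|\le C\qquad\text{for all }a\in\ZZ^N\text{ and }0\neq u\in W_w .
\end{equation}
\end{lem}

\begin{proof}
A semilinear bijection changes $v$ by a bounded amount. Apply Theorem~\ref{Dieudonne} to $x_1$. On the summand $H_c$, the quantity $v(x_1^ju)-v(u)-jc$ is bounded uniformly in $j\in\ZZ$ and $u\neq0$. It follows that $H_c$ is the set of all $u\in\widehat W$ for which $v(x_1^ju)-jc$ is bounded below as $j$ runs over $\ZZ$. The operators $x_i^{\pm1}$ commute with $x_1$, so they preserve this set. Now decompose each $H_c$ with respect to $x_2$, and continue in the same way. Adding the estimates for the $N$ variables gives \eqref{growth}.
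\end{proof}

We define $\Sl(M)$ to be the multiset in which $w$ has multiplicity $\dim_{\widehat F}W_w$. It has $m$ elements.

\subsection{Completion and reduction modulo $t$}
Let $D^\circ=k[\![t]\!][x^{\pm1}][\theta]\subset D$. This ring is left and right noetherian, and $t$ is central in it. Let $\widehat D^\circ$ be its $t$-adic completion, and put $\widehat D=\widehat D^\circ[1/t]$. By the Artin--Rees lemma for a central element, $\widehat D^\circ$ is flat over $D^\circ$, and the functor $\widehat D^\circ\otimes_{D^\circ}-$ agrees with $t$-adic completion on finitely generated modules.

The next lemma is the version for the torus of R\k{a}czka's base change result \cite[Lemmas 3.4 and 3.5]{Ra2}.

\begin{lem}\label{completion}
The complex $\Kos(\widehat D\otimes_DM)$ computes $H^\bullet_{\dR}(\TT,M)$.
\end{lem}

\begin{proof}
Put $A=\cO(\TT)$ and $D_\TT=A[\theta]\subset\widehat D$. The de Rham cohomology is computed by $\Kos(D_\TT\otimes_DM)$. The ring $D_\TT$ is flat as a right $D$-module, because $A$ is flat over $K[x^{\pm1}]$.

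Every element of $D_\TT$ is uniquely a finite sum $\sum\theta^\alpha g_\alpha$ with $g_\alpha\in A$. Every element of $\widehat D$ is uniquely a series of the same form with $g_\alpha\to0$. For left multiplication by the $\theta_i$, these two rings therefore behave as the polynomial ring and the Tate algebra over $A$. Both Koszul complexes have cohomology only in degree $N$, where it equals $A$. So $\Kos(D_\TT)\to\Kos(\widehat D)$ is a quasi-isomorphism of bounded complexes of flat right $D$-modules. Its cone is a bounded acyclic complex of flat modules, and hence stays acyclic after tensoring with $M$.
\end{proof}

We also need the invariance of the Euler characteristic under reduction; compare \cite[Lemma 3.3]{Ra1}.

\begin{lem}\label{euler}
Let $C$ be a bounded complex of $t$-adically complete, torsion-free $k[\![t]\!]$-modules. If $C/tC$ has finite dimensional cohomology, then so does $C[1/t]$, and the two complexes have the same Euler characteristic.
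\end{lem}

\begin{proof}
A $k$-linear section of $C^i\to C^i/tC^i$ identifies $C^i$ with $(C^i/tC^i)[\![t]\!]$. The differential becomes $d_0+t\delta$, where $d_0$ is the differential of $C/tC$. Choose a deformation retraction of $C/tC$ onto its cohomology. The series in the homological perturbation lemma converge $t$-adically. They give a homotopy equivalence between $C$ and a complex whose terms are the finite free modules $H^i(C/tC)[\![t]\!]$.
\end{proof}

\subsection{Proof of Proposition \ref{IndexSlopes}}

\begin{proof}
Choose a finite set $G$ of generators of $M$ whose image spans $W$ over $F$. Put
\[
M^\circ=D^\circ G\subset M,\qquad \overline M=M^\circ/tM^\circ .
\]

We first check that $\overline M$ is holonomic on $\GG^N_{m,k}$. Filter $D^\circ$ by the degree in the generators $x_i^{\pm1}$ and $\theta_i$. The $k[\![t]\!]$-module $D^\circ_{\le j}G$ is finitely generated and torsion-free. Its rank is $\dim_KD_{\le j}G=O(j^N)$, since $M$ is holonomic. Its image in $\overline M$ therefore has dimension $O(j^N)$ over $k$, as required.

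The completion $\widehat D^\circ\otimes_{D^\circ}M^\circ$ is torsion-free, and its reduction is $\overline M$. Lemmas~\ref{completion} and~\ref{euler} show that $H^\bullet_{\dR}(\TT,M)$ is finite dimensional. Together with Theorem~\ref{LoeserSabbah} they give
\begin{equation}\label{reduced}
(-1)^N\chi(\TT,M)=\dim_{k(\theta)}k(\theta)\otimes_{k[\theta]}\overline M .
\end{equation}

Let $W^\circ=\cO_{\widehat F}\otimes_{k[\![t]\!][\theta]}M^\circ$. By flatness this is a submodule of $\widehat W$, and the vector space in \eqref{reduced} is $W^\circ/tW^\circ$. If $Q$ denotes the lattice of $\widehat W$ spanned by $G$, then
\[
W^\circ=\sum_{a\in\ZZ^N}x^aQ .
\]
Let $w\neq0$, and choose $a$ with $\langle a,w\rangle<0$. By \eqref{growth}, the lattices $x^{ja}(Q\cap W_w)$ with $j\ge0$ exhaust $W_w$. Hence $W^\circ\supset W_w$. On the other hand, \eqref{growth} shows that the projection of $W^\circ$ to $W_0$ is bounded, so it is a lattice $Q_0$ in $W_0$. Thus
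\[
W^\circ=Q_0\oplus\bigoplus_{w\neq0}W_w .
\]
The summands $W_w$ are divisible by $t$. So $W^\circ/tW^\circ=Q_0/tQ_0$, which has dimension $\dim W_0$.
\end{proof}

\section{Slopes and the $p$-cycle}\label{Curvature}

We keep the notation of Section~\ref{Torus}. The purpose of this section is to recover the slopes from the reductions of $M$. We write $x$ for the identity embedding of $\GG_m^N$.

\begin{prop}\label{SlopesCycle}
For almost all reductions $\varphi$ we have $\Val(\Lambda(M_\varphi),x)=\Sl(M)$.
\end{prop}

\subsection{Products of dominant matrices}
We will have to control a product of $p$ matrices through conditions that do not depend on $p$. Fix integers $c_1\le\dots\le c_m$. Call $r\in\{1,\dots,m\}$ a \emph{break} if $r=m$ or $c_r<c_{r+1}$. Consider a valued field containing an element $t$ of valuation $1$. A matrix over this field is \emph{dominant of type $(c_1,\dots,c_m)$} if it has the form $\Delta B$, where
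\begin{itemize}
\item $\Delta=\operatorname{diag}(t^{c_1},\dots,t^{c_m})$,
\item the entries of $B$ lie in the valuation ring, and
\item the leading principal $r\times r$ minor of $B$ is a unit for every break $r$.
\end{itemize}

\begin{lem}\label{product}
Let $A_1,\dots,A_p$ be dominant of type $(c_1,\dots,c_m)$. Then the eigenvalues of $\Pi=A_1\cdots A_p$ have valuations $pc_1,\dots,pc_m$.
\end{lem}

\begin{proof}
For each $r$ we have $\bigwedge^rA_j=t^{c_1+\dots+c_r}C_j$ with $C_j$ integral. Suppose that $r$ is a break. Then all rows of $C_j$ vanish modulo the maximal ideal, except the row indexed by $\{1,\dots,r\}$, and the diagonal entry of that row is a unit. This property is preserved under products, and a matrix that has it has unit trace. Therefore
\[
v\Bigl(\tr\textstyle\bigwedge^r\Pi\Bigr)\ge p(c_1+\dots+c_r),
\]
with equality at every break. These traces are, up to sign, the coefficients of the characteristic polynomial of $\Pi$. The inequalities determine its Newton polygon, and the lemma follows.
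\end{proof}

\begin{lem}\label{basis}
Let $a\in\ZZ^N$. Suppose that the numbers $\langle a,w\rangle$, $w\in\Sl(M)$, are integers, and list them as $c_1\le\dots\le c_m$. Then $W$ has an $F$-basis in which the matrix of $x^a$ is dominant of type $(c_1,\dots,c_m)$.
\end{lem}

\begin{proof}
By \eqref{growth}, the positive and negative powers of $t^{-\langle a,w\rangle}x^a$ are uniformly bounded on $W_w$. The sum of the images of a lattice under these powers is therefore a lattice, and the operator maps it onto itself. Taking bases of these lattices, in a suitable order, we obtain a basis of $\widehat W$ in which $x^a$ has matrix $\Delta B$. Here $B\in\mathrm{GL}_m(\cO_{\widehat F})$ is block diagonal, with one block for each $w$. This matrix is dominant.

Since $F$ is dense in $\widehat F$, we can pass to a basis of $W$ by a transition matrix $g$ arbitrarily close to the identity. The matrix of $x^a$ becomes
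\[
g^{-1}\Delta B\,\tau_a(g)=\Delta\cdot(\Delta^{-1}g^{-1}\Delta)\,B\,\tau_a(g).
\]
For $g$ close enough to the identity, the factor following $\Delta$ is integral and congruent to $B$ modulo $t$. So the new matrix is dominant as well.
\end{proof}

\subsection{Reduction of the Mellin transform}
For a reduction $\varphi\colon R\to L$, put
\[
W_\varphi=L(\theta)\otimes_{L[\theta]}M_\varphi,
\]
and give $L(\theta)$ the Gauss valuation. In characteristic $p$ we have $\tau_a^p=1$, so $x^{pa}$ is an $L(\theta)$-linear operator on $W_\varphi$.

\begin{lem}\label{specialization}
Let $a$ and $c_1,\dots,c_m$ be as in Lemma~\ref{basis}. For almost all $\varphi$, the space $W_\varphi$ has dimension $m$, and the eigenvalues of $x^{pa}$ on it have valuations $pc_1,\dots,pc_m$.
\end{lem}

\begin{proof}
For a finitely generated ring $R\subset K$, let $R(\theta)$ be the localization of $R[\theta]$ at the polynomials whose lexicographically leading coefficient is a unit. This set of polynomials is multiplicative and stable under integer translations of $\theta$. So we can form the skew Laurent polynomial ring
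\[
\cE_R=\bigoplus_{b\in\ZZ^N}R(\theta)\,x^b .
\]
The union of these rings is $\cE_K=\bigoplus_bF\,x^b$. Every reduction $\varphi\colon R\to L$ extends to a homomorphism $R(\theta)\to L(\theta)$ that commutes with the translations.

Take the basis of $W$ given by Lemma~\ref{basis}. For $R$ large, the matrices of $x_1,\dots,x_N$ in this basis lie in $\mathrm{GL}_m(R(\theta))$. The $R(\theta)$-span $W_R$ of the basis is then an $\cE_R$-module, and these matrices give a finite presentation of it. If $M_R$ is a model of $M$, then $R(\theta)\otimes_{R[\theta]}M_R$ is also a finitely presented $\cE_R$-module. The two modules become isomorphic over $\cE_K$. Hence they are isomorphic once $R$ is large enough.

It follows that $W_\varphi\simeq L(\theta)\otimes_{R(\theta)}W_R$ for almost all $\varphi$. In particular, $W_\varphi$ has a basis in which $x^a$ has the matrix $A=\varphi(\Delta B)$, where $\Delta B$ is the dominant matrix of Lemma~\ref{basis}.

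A reduction preserves the Gauss valuation of a given element of $R(\theta)$ as soon as it respects the nonzero coefficients of a numerator and a denominator. Apply this to $t$, to the entries of $B$, and to the leading principal minors of $B$. We find that $A$ is dominant of type $(c_1,\dots,c_m)$ for almost all $\varphi$. The same is then true of each $\tau_a^j(A)$, since $\tau_a$ is an isometry fixing $\varphi(t)$. The matrix of $x^{pa}$ is
\[
A\,\tau_a(A)\cdots\tau_a^{p-1}(A),
\]
so Lemma~\ref{product} applies.
\end{proof}

\subsection{Proof of Proposition \ref{SlopesCycle}}

\begin{proof}
Let $(x,s)$ be the coordinates on $T^*\GG_m^N$ in which a covector is written $\sum s_i\dlog x_i$. Since $\theta_i^{[p]}=\theta_i$, we have
\[
\psi(x_i)=x_i^p,\qquad\psi(s_i)=\theta_i^p-\theta_i .
\]
Thus $\psi$ identifies $L(s)$ with the subfield $L'=L(\theta_1^p-\theta_1,\dots,\theta_N^p-\theta_N)$ of $L(\theta)$. The residues of the elements $\theta_i^p-\theta_i$ are algebraically independent over the residue field of $L$, and $\psi$ raises constants to the $p$-th power. Hence
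\begin{equation}\label{scaling}
v(\psi(h))=p\,v(h)\qquad\text{for all }h\in L(s).
\end{equation}
The extension $L(\theta)/L'$ is Galois of degree $p^N$. Its Galois group consists of the translations $\tau_b$, which are isometries.

The ring $L[\theta]$ is finite over $\psi(L[s])$. So the generic fibre over $\AA^N$ of the sheaf $M_\varphi$ on $T^*\GG_m^N$ is $W_\varphi$, regarded through $\psi$ as a module over $L(s)[x^{\pm1}]$. The cycle of this module is $p^NZ$, where $Z$ is the zero-cycle that defines $\Val(\Lambda(M_\varphi),x)$.

Let $a$ be as in Lemma~\ref{basis}, and let $\varphi$ satisfy the conclusion of Lemma~\ref{specialization}. Then $Z$ has degree $m$. The characteristic polynomial of $x^{pa}$ on $W_\varphi$ over $L'$ is the product of the $p^N$ Galois conjugates of its characteristic polynomial over $L(\theta)$. These conjugates all have the same Newton polygon. So the valuations of the roots form $p^N$ copies of the multiset $\{pc_1,\dots,pc_m\}$. On the other hand, this polynomial is obtained by applying $\psi$ to the coefficients of
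\[
\prod_z\bigl(X-x^a(z)\bigr)^{p^N}\in L(s)[X],
\]
where $z$ runs over the geometric points of $Z$ with multiplicity. By \eqref{scaling}, the numbers $v(x^a(z))$ are $c_1,\dots,c_m$. In other words, the multisets $\Val(\Lambda(M_\varphi),x)$ and $\Sl(M)$ have the same image under the linear form $\langle a,-\rangle$.

It remains to choose finitely many such forms, independently of $\varphi$. Let $b$ be a common denominator of the coordinates of the slopes, and put
\[
a_j=b\,(1,j,j^2,\dots,j^{N-1}),\qquad 0\le j\le (N-1)\binom{2m}{2}.
\]
For almost all $\varphi$, the conclusion of the previous paragraph holds for all the $a_j$. The two multisets together contain at most $2m$ distinct points of $\RR^N$. The difference of two of these points is orthogonal to at most $N-1$ of the $a_j$. Hence some form $\langle a_j,-\rangle$ separates all the points, and the two multisets are equal.
\end{proof}

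\section{Proof of the Main Theorem \ref{Main} and its consequences}

\begin{proof}[Proof of Theorem \ref{Main}]
For (1) we may replace $V$ by $V'$. Then $f_+M$ is a holonomic module on $\GG_m^N$, and $f$ restricts to a closed embedding $U_f\to\TT$ of codimension $N-n$. Lemma~\ref{embedding} gives
\[
\chi(U_f,M)=(-1)^{N-n}\chi(\TT,f_+M).
\]
By Proposition~\ref{IndexSlopes}, the number $(-1)^n\chi(U_f,M)$ is therefore the multiplicity of $0$ in $\Sl(f_+M)$. By Proposition~\ref{SlopesCycle} and Lemma~\ref{push}, for almost all $\varphi$ we have
\begin{equation}\label{allslopes}
\Sl(f_+M)=\Val\bigl(\Lambda((f_+M)_\varphi),x\bigr)=\Val\bigl(\Lambda(M_\varphi),f_\varphi\bigr).
\end{equation}
This proves (1).

For (2), consider the spectral sequence of the alternating \v{C}ech complex of the cover. Its first page consists of finitely many finite dimensional spaces, so
\[
\chi(U,M)=\sum_{I\ne\emptyset}(-1)^{|I|-1}\chi(U_{f_I},M).
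\]
Now apply (1) to each term.
\end{proof}

\begin{proof}[Proof of Theorem \ref{OneCycle}]
For each finite set $S\subset K^\times$, choose a reduction $\varphi_S$ that respects $S$, and let $L_S$ be its target. Choose an ultrafilter on the set of all such $S$ that contains every set of the form $\{S:S\supset S_0\}$. The ultraproduct $\mathbf L$ of the $L_S$ is an algebraically closed valued field. The map $a\mapsto(\varphi_S(a))_S$ embeds $K$ in $\mathbf L$ as a valued field.

Cover $V$ by finitely many affine open subsets and embed them in affine spaces. By Lemmas~\ref{push} and~\ref{degree}, there is a bound, independent of $S$ for large $S$, on the number of components of $\Lambda(M_{\varphi_S})$, on their multiplicities, and on the degrees of their preimages in the cotangent bundles of these affine spaces. On a set belonging to the ultrafilter we can therefore write
\[
\Lambda(M_{\varphi_S})=\sum_{j=1}^{l}\mu_j\,[Y_{j,S}]
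\]
with $l$ and the $\mu_j$ independent of $S$. A variety of bounded degree is cut out set-theoretically by equations of bounded degree, and its irreducibility and dimension are definable in terms of the coefficients of these equations. So the ultraproduct of the sets $Y_{j,S}(L_S)$ is the set of $\mathbf L$-points of an irreducible $n$-dimensional subvariety $Y_j\subset T^*V_{\mathbf L}$. Put $\Lambda=\sum_j\mu_j[Y_j]$.

Fix a unit domain $U_f$. Let $\Omega$ be the ultraproduct of valued algebraic closures of the fields $L_S(s)$. It is algebraically closed and contains $\mathbf L(s)$, on which it induces the Gauss valuation. By \eqref{allslopes}, the zero-cycles that define $\Val(\Lambda(M_{\varphi_S}),f_{\varphi_S})$ have a fixed degree $m$ for large $S$.

The generic fibre of $q^{-1}(Y_{j,S})$ over $\AA^N$ is either empty or the spectrum of a field of degree at most $m$ over $L_S(s)$. This field is separable when $p>m$, so each of its geometric points is counted with multiplicity $\mu_j$. The same holds for $Y_j$, since $\mathbf L$ has characteristic zero. By \L o\'s's theorem, the $\Omega$-points of $q^{-1}(Y_j)$ over $s$ form the ultraproduct of the corresponding finite sets for the $Y_{j,S}$, and the condition $v(f_1)=\dots=v(f_N)=0$ is preserved. Thus
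\[
\nu(\Lambda,f)=\nu\bigl(\Lambda(M_{\varphi_S}),f_{\varphi_S}\bigr)
\]
for all $S$ in a set belonging to the ultrafilter. Theorem~\ref{Main} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Consequences}]
(1) The sheaf $E_\varphi$ is finite and torsion-free over the ring of $p$-th powers of functions. So its $p$-cycle is determined by the joint eigenvalues of the $p$-curvature at the generic points of $V_\varphi$. The $p$-curvature of the dual connection is minus the transpose. Hence $\Lambda(E^\vee_\varphi)$ is the image of $\Lambda(E_\varphi)$ under multiplication by $-1$ on the cotangent fibres. The substitution $s\mapsto-s$ preserves the Gauss valuation, so the two cycles have the same numbers $\nu$. Now apply Theorem~\ref{Main}.

(2) By Theorem~\ref{Main}, it suffices to show that $\Lambda(M_\varphi\otimes E_\varphi)=\rho\,\Lambda(M_\varphi)$. This is local, so we choose \'etale coordinates. The element $\psi(\partial_i)$ acts on the tensor product as $\psi(\partial_i)\otimes1+1\otimes\psi(\partial_i)$. Letting it act as $\psi(\partial_i)\otimes1$ instead gives a second structure of a sheaf on $T^*V_\varphi$. For the second structure, the tensor product is locally isomorphic to $M_\varphi^{\oplus\rho}$, because the $p$-curvature is $\cO$-linear.

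The operators $1\otimes\psi(\partial_i)$ are nilpotent, and they commute with each other and with both structures. The powers of the ideal they generate define a finite filtration, and the two structures agree on its graded pieces. So they have the same cycle.

(3) For each $i$, apply the Mayer--Vietoris sequence to the cover of $\{|g_i|\le1\}$ by $\{|g_i|=1\}$ and $\{|g_i-1|=1\}$. This expresses $\chi(U,M)$ as a signed sum of $3^r$ terms $\chi(U_f,M)$. In each term the components of $f$ are polynomials, and their product $h$ has degree at most $2d$. On the open set $\{h\ne0\}$, the graph of $\sum s_i\dlog f_i$ in $\AA^{2n}$ is cut out by the $n$ equations
\[
h\,\xi_j=\sum_is_i\,\frac{h}{f_i}\,\partial_jf_i,\qquad j=1,\dots,n,
\]
each of degree at most $2d+1$. By Lemma~\ref{degree} and B\'ezout's inequality for isolated intersection points,
\[
0\le\nu\bigl(\Lambda(M_\varphi),f_\varphi\bigr)\le e\,(2d+1)^n .
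\]
The bound follows from Theorem~\ref{Main}.
\end{proof}

\end{document}
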